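\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Constant mean curvature hypersurfaces of Delaunay type\\ with an arbitrary limit measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every probability measure on a closed connected Riemannian manifold of dimension at least three is the limit of the normalized area measures of connected embedded hypersurfaces of constant mean curvature $H\to\infty$. The hypersurfaces are built along geodesic nets. We also show that their Hausdorff limits need not be minimal.
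\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The history and the main result}

Throughout, $(M^{n+1},g)$ is a closed connected Riemannian manifold and $n\geq2$. We study closed embedded constant mean curvature (CMC) hypersurfaces of $M$ whose mean curvature $H$ tends to infinity. The first examples are due to Ye \cite{Ye}. They are spheres which shrink to a nondegenerate critical point of the scalar curvature. Pacard and Xu \cite{PX} treated degenerate critical points. Mazzeo and Pacard \cite{MP} found CMC tubes around a nondegenerate closed geodesic, and Mahmoudi, Mazzeo and Pacard \cite{MMP} found them around a nondegenerate minimal submanifold of codimension at least two. In both results $H$ has to avoid a sequence of gaps. For $n=2$, Ma \cite{Ma} constructed tori of Delaunay type along a nondegenerate closed geodesic, for a discrete set of values of $H$.

These works raise the problem of deciding where CMC hypersurfaces can condense. Mazzeo and Pacard conjectured that, under natural bounds, a limit submanifold is minimal. The paper \cite{MMP} asks for a characterization of the limits and suggests that singular ones, such as Steiner trees, should occur. Butscher and Mazzeo \cite{BM} single out the same question, with geodesic networks as the first guess. They construct chains of spheres along a segment in an axially symmetric manifold. The work closest to ours is Butscher's preprint \cite{Bu}. It gives a gluing construction, for $n=2$ and a sequence of values of $H$, along nondegenerate networks of curves which solve an equation involving the scalar curvature. The existence of nontrivial networks of that kind is left open there.

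We solve the problem for limits in the sense of measures. There is no restriction at all on the limit, and no hypothesis on the metric is needed. In rough form the main theorem is the following.

\begin{thm}\label{main}
Let $\mu$ be a Borel probability measure on $M$. For every sufficiently large $H$ there is a connected closed embedded hypersurface $\Sigma_H$ of constant mean curvature $H$, such that
\[
\frac{1}{|\Sigma_H|}\int_{\Sigma_H}\varphi\longrightarrow\int_M\varphi\,d\mu\qquad(H\to\infty)
\]
for all $\varphi\in C^0(M)$. At the same time, the normalized stress of $\Sigma_H$ can be made to converge to that of any prescribed nonzero stationary varifold of positive dimension.
\end{thm}

The stress is defined in Section \ref{sec2}, and Theorem \ref{rigorous} is the precise statement. The CMC equation says that the stress is divergence free. For tubes, area and stress are distributed in the same way, which is why their limits are minimal. Theorem \ref{main} shows that in general the two are independent.

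\begin{cor}
Connected embedded CMC hypersurfaces can equidistribute in $M$. They can also concentrate in measure on any given closed submanifold, whether it is minimal or not.
\end{cor}

For comparison, the equidistribution theorem of Marques, Neves and Song \cite{MNS} for minimal hypersurfaces concerns generic metrics and averages over many hypersurfaces.

A vanishing fraction of our $\Sigma_H$ spreads over all of $M$. In general one cannot keep $\Sigma_H$ near the support of $\mu$. For instance, by Alexandrov's theorem a small ball in a flat torus contains no connected closed embedded CMC hypersurface other than round spheres. We do not characterize the Hausdorff limits, but we obtain many new ones.

\begin{thm}\label{netthm}
Every nondegenerate weighted geodesic net whose angles exceed $\pi/3$ is the Hausdorff limit of connected embedded CMC hypersurfaces $\Sigma_H$, defined for all large $H$.
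\end{thm}

\begin{thm}\label{negthm}
If $M$ has negative sectional curvature, the same conclusion holds for every weighted geodesic net which is not a simple closed geodesic. It also holds for the image of every harmonic map from a closed connected manifold to $M$ which has rank at least two everywhere. These images include closed embedded surfaces which are not minimal.
\end{thm}

The hypersurfaces above have small necks, so their second fundamental form is not $O(H)$. The conjecture in \cite[Section 1]{MP} assumes more. It concerns a partial foliation by hypersurfaces $\Sigma_\rho$, where $\rho$ ranges over a sequence of disjoint intervals tending to $0$. The principal curvatures of $\Sigma_\rho$ have sum $(n-1)/\rho$ and are $O(1/\rho)$, and $\Sigma_\rho$ lies within $O(\rho)$ of a closed submanifold. The conjecture asserts that this submanifold is minimal. A separate and elementary example shows that this fails as well.

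\begin{prop}\label{MPprop}
For each $n\geq2$ there are a metric on the torus $T^{n+1}$ and a non-minimal embedded $2$-torus $K$ for which these hypotheses hold. The leaves $\Sigma_\rho$ are connected, embedded and pairwise disjoint, and their Hausdorff distance to $K$ is $O(\rho)$.
\end{prop}

Several ideas in the proof are borrowed. Gluing spheres by Delaunay necks, with dislocations and balancing, is due to Kapouleas \cite{Ka}, and to Breiner and Kapouleas \cite{BK} in higher dimensions. The forces are those of Korevaar, Kusner and Solomon \cite{KKS}, and weighted spaces are used as in \cite{MP2}. Our stable nets are a version of the prestress stable frameworks of \cite{CW}. The duality between cables and expanding motions is familiar from \cite{RW,BMMS}. Lemma \ref{voronoi} combines Maxwell's reciprocal figures with Chew's meshing idea \cite{Chew}.

The paper is arranged as follows.

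In Section \ref{sec2} we state the results precisely and build an initial hypersurface out of spheres and necks.

In Section \ref{sec3} we invert its Jacobi operator up to finitely many functions on each sphere. The bound does not depend on the number of spheres.

In Section \ref{sec4} we remove these functions by a degree argument and prove Theorem \ref{netthm}.

In Section \ref{sec5} we construct the nets. We enlarge the angles of a stable net by splitting its edges into parallel strands, and we put almost all the length where we want it by adding light rungs between the strands. We then approximate any stationary varifold by stable nets, which proves Theorem \ref{main}.

In Section \ref{sec6} we prove Theorem \ref{negthm} and Proposition \ref{MPprop}. Three lemmas are proved in the appendices.

\section{Geometry of nets and Delaunay type hypersurfaces}\label{sec2}

\subsection{Tensions, nets and the precise statement}

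The mean curvature is the sum of the principal curvatures, so the unit sphere of $\R^{n+1}$ has $H=n$. If $\Sigma=\partial\Omega$ has constant mean curvature $H$, its \emph{stress} is the functional
\[
\mathcal T_\Sigma(A)=\int_\Sigma\tr_\Sigma A-H\int_\Omega\tr A
\]
on symmetric $2$-tensors $A$. It vanishes on Lie derivatives of $g$.

A \emph{tension} is a functional $\sigma(A)=\int A(v,v)\,dV(x,v)$, where $V$ is a probability measure on the unit tangent bundle with $\int\ip{\nabla_vX}{v}\,dV=0$ for all smooth vector fields $X$. A nonzero stationary $k$-varifold, $k\ge1$, gives a tension by averaging over the unit vectors of each $k$-plane and normalizing the mass. This is the normalized stress of the varifold in Theorem \ref{main}.

\begin{Def}
Let $K\subset M$ be compact, $\mu$ a probability measure and $\sigma$ a tension. We call $(K,\mu,\sigma)$ attainable if for all large $H$ there is a domain $\Omega_H$, with smooth connected boundary $\Sigma_H$ of constant mean curvature $H$, such that as $H\to\infty$
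\begin{itemize}
\item $\Sigma_H\to K$ in Hausdorff distance;
\item the normalized area measure of $\Sigma_H$ converges weakly to $\mu$;
\item $\mathcal T_{\Sigma_H}(g)>0$ and $\mathcal T_{\Sigma_H}/\mathcal T_{\Sigma_H}(g)\to\sigma$ in the norm dual to $C^1$.
\end{itemize}
\end{Def}

The three convergences are metrizable, and for tensions the last one is weak convergence. By a diagonal argument, \emph{a limit of attainable triples is attainable}.

A \emph{net} is a finite connected graph $\Gamma$ embedded in $M$, whose edges $e$ are geodesics with weights $w_e>0$, and which is balanced: $\sum w_eT_e=0$ at every vertex, where the $T_e$ are the outgoing unit tangents. Its \emph{angles} are the angles between distinct outgoing tangents at a vertex. We write $\mu_\Gamma$ for the normalized length measure, without weights. We write $\sigma_\Gamma$ for the tension proportional to $A\mapsto\sum_ew_e\int_eA(T,T)$.

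\begin{Def}
A flex of $\Gamma$ is a continuous, piecewise smooth vector field $X$ along $\Gamma$ with $\ip{\nabla_TX}{T}=0$. On flexes consider the quadratic form
\[
I(X)=\sum_ew_e\int_e\big(|\nabla_TX|^2-\ip{R(X,T)T}{X}\big).
\]
The net is nondegenerate if the null space of $I$ consists of restrictions of Killing fields of $M$. It is stable if in addition $I\geq0$.
\end{Def}

These notions are unchanged by adding vertices of valence two. By doing so we can arrange that no closed edge contains a pair of conjugate points. In that case, for small $\xi\in\bigoplus_vT_vM$, let $L_e(\xi)$ be the length of the geodesic near $e$ which joins the displaced vertices $\exp_v\xi_v$. Put
\[
L_e=L_e(0),\qquad B=(dL_e(0))_e,\qquad Q=\operatorname{Hess}\Big(\sum_ew_eL_e\Big)(0),
\]
and let $\kk$ be the space of restrictions of Killing fields to the vertices. Then $B\kk=0$ and $Q\kk=0$. We fix a linear choice of a Killing field extending each element of $\kk$.

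Every flex is the $I$-orthogonal sum of a flex which is a Jacobi field on each edge and of a normal field which vanishes at the vertices. Flexes of the first kind correspond to $\xi\in\ker B$, with $I=\ip{Q\xi}{\xi}$. On the second kind $I$ is positive definite. Hence $\Gamma$ is nondegenerate if and only if $Q|_{\ker B}$ has null space $\kk$. It is stable if and only if $Q$ is positive definite on $\ker B\cap\kk^\perp$.

\begin{thm}\label{rigorous}
\begin{enumerate}
\item For every probability measure $\mu$ and every tension $\sigma$, the triple $(M,\mu,\sigma)$ is attainable.
\item If $\Gamma$ is a nondegenerate net whose angles exceed $\pi/3$, then $(\Gamma,\mu_\Gamma,\sigma_\Gamma)$ is attainable.
\item Let $M$ have negative sectional curvature, and let $K$ be a net or the image of a harmonic map as in Theorem \ref{negthm}. For every probability measure $\mu$ on $K$ there is $\sigma$ such that $(K,\mu,\sigma)$ is attainable.
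\end{enumerate}
\end{thm}

\subsection{The initial hypersurface}

Until the end of Section \ref{sec4} we put
\[
\e=n/H,\qquad t=\e^{1/2},
\]
and, unless stated otherwise, we use the metric $g_\e=\e^{-2}g$. The mean curvature to be reached is then $n$. In normal coordinates $g_\e$ is Euclidean up to $O(\e^2|x|^2)$, with the corresponding bounds on derivatives. The symbol $o(\cdot)$ refers to $\e\to0$. We write $\log_x=\exp_x^{-1}$, and $P$ denotes parallel transport along a short geodesic.

\subsubsection{Delaunay necks}

Use coordinates $(x',z)\in\R^n\times\R$, and put $r=|x'|$ and $r_0=1/100$. For small $F>0$ let $\lambda=\lambda(F)$ be the smallest positive root of $\lambda^{n-1}-\lambda^n=F$. The Delaunay hypersurface of mean curvature $n$ and waist radius $\lambda$ is given by
\begin{equation}\label{ode}
r''=(n-1)\frac{1+r'^2}{r}-n(1+r'^2)^{3/2},\qquad r(0)=\lambda,\quad r'(0)=0.
\end{equation}
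It satisfies $r^{n-1}(1+r'^2)^{-1/2}-r^n=F$. Its neck $D_F$ is therefore the union of the two graphs $z=\pm h_F(r)$, $\lambda\leq r\leq5r_0$, where
\[
h_F(r)=\int_\lambda^r\Phi(s+Fs^{1-n})\,ds,\qquad\Phi(s)=\frac{s}{\sqrt{1-s^2}}.
\]
We define $a(F)=h_F(r_0)-1+\sqrt{1-r_0^2}$.

\begin{lem}\label{neck}
As $F\to0$ the following hold.
\begin{enumerate}
\item $\lambda^{-1}D_F$ converges smoothly on compact sets to a catenoid. At scale $r$ the geometry of $D_F$ is uniformly bounded, and it becomes flat where $\lambda\ll r\ll1$. Also $h_F\geq c(\lambda+r^2)$ for $r\geq2\lambda$.
\item $h_F=a(F)+1-\sqrt{1-r^2}+O(F)$ in every $C^k([r_0,5r_0])$.
\item $a(F)\sim F\log(1/F)$ if $n=2$, and $a(F)\sim c_nF^{1/(n-1)}$ with $c_n>0$ if $n\geq3$.
\end{enumerate}
\end{lem}

The proof is in Appendix \ref{appA}. Put $a=a(t)$ and $\tau=t+a^2$. By the third item,
\begin{equation}\label{scales}
a\to0,\qquad\tau=o(a),\qquad\tau=O(\lambda(t)),\qquad a(tw)=a\,w^{1/(n-1)}+o(a),
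\end{equation}
the last one locally uniformly in $w>0$.

\subsubsection{Configurations}

Consider a finite oriented graph. We call its nodes $b$ \emph{beads} and its links $j$ \emph{necks}. The neck $j$ goes from the bead $j^-$ to the bead $j^+$. A \emph{configuration} consists of points $x_b,y_j\in M$ and vectors $f_j=F_jv_j\in T_{y_j}M$, where $|v_j|=1$. Its \emph{dislocations} are
\[
\zeta_j^\pm=\log_{y_j}x_{j^\pm}\mp(1+a(F_j))v_j.
\]
Fix $C_0>1$. The configuration is \emph{admissible} if $C_0^{-1}\leq F_j/t\leq C_0$, if $|\zeta_j^\pm|\leq a$, and if at each $x_b$ the directions to the adjacent points $y_j$ make angles at least $\pi/3$. In Sections \ref{sec2} and \ref{sec3} and Subsections \ref{sub41} and \ref{sub42}, all estimates depend only on $M$ and $C_0$, and not on the graph.

Let $\chi(r)$ be a cutoff function which is $1$ for $r\leq r_0$ and $0$ for $r\geq2r_0$. Start with the abstract disjoint union of the unit geodesic spheres centred at the $x_b$. For each neck use normal coordinates $(x',z)$ at $y_j$, with $\partial_z=v_j$. The cap of the sphere $j^\pm$ which faces the origin is a graph $z=s^\pm(x')$ over $\{r\leq5r_0\}$. Replace the two caps by
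\[
z=\pm\chi h_{F_j}+(1-\chi)s^\pm,\qquad\lambda(F_j)\leq r\leq5r_0.
\]
The result is a closed immersed hypersurface $S$, with outward normal $\nu$. We extend $r$ to the rest of $S$ by the constant $5r_0$. Put
\[
\|u\|_{k,\gamma}=\sup_{p\in S}\,r(p)^{-\gamma}\|u\|_{C^{k,1/2}(B_p)},
\]
where $B_p$ is the ball of radius $1/10$ about $p$. Both the ball and the H\"older norm are taken in the induced metric multiplied by $r(p)^{-2}$.

\subsection{The mean curvature of the perturbed hypersurface}

We need two families of functions on $S$. Let $\alpha\in T_{y_j}M$. Compute $(\Delta+n)(\chi\ip{\alpha}{\nu})$ on the cap through the origin of the Euclidean unit sphere centred at $\pm v_j$. Transfer it to the sheet $\pm$ of the neck by means of $x'$, and call it $Z_j^\pm(\alpha)$. It is supported in $\{r_0\leq r\leq2r_0\}$.

Let $\beta\in T_{x_b}M$. On the bead $b$ put $\psi_b=1-\chi(r/2)$ and $\theta=\log_{x_b}$, and define $W_b(\beta)=\psi_b\ip{\beta}{\theta}$. It is supported where $S$ coincides with the geodesic sphere.

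For collections $\alpha=(\alpha_j^\pm)$ and $\beta=(\beta_b)$ we write $Z(\alpha)$ and $W(\beta)$ for the sums, and $|\alpha|$ and $|\beta|$ for the maximum norms. Let $S_u$ be the normal exponential graph of $u$ over $S$. Let $\mathcal L=\Delta_S+|A_S|^2+\operatorname{Ric}(\nu,\nu)$ be the Jacobi operator.

\begin{lem}\label{meancurv}
For an admissible configuration and small $\|u\|_{2,3/2}$,
\[
H(S_u)-n=Z(\zeta)+E-\mathcal Lu+\mathcal N(u),
\]
where $\|E\|_{0,-1/2}\leq C\tau$, $\mathcal N(0)=0$ and
\[
\|\mathcal N(u)-\mathcal N(u')\|_{0,-1/2}\leq C(\|u\|_{2,3/2}+\|u'\|_{2,3/2})\|u-u'\|_{2,3/2}.
\]
\end{lem}

\begin{proof}
The geodesic spheres have mean curvature $n+O(\e^2)$. On $\{r\leq r_0\}$ the Euclidean mean curvature is $n$, while $|x|\leq Cr$ and $|A_S|\leq C/r$. So the error is $O(\e^2)$ there too.

Consider $\{r_0\leq r\leq2r_0\}$. By Lemma \ref{neck}, the neck is within $O(t)$ of the unit sphere centred at $\pm(1+a(F_j))v_j$. The geodesic sphere is within $O(\e^2)$ of the translate of this sphere by $\zeta_j^\pm$. Hence $S$ is the normal graph of $-\chi\ip{\zeta_j^\pm}{\nu}+O(t+a^2)$ over the translate, and its mean curvature is $n+Z_j^\pm(\zeta_j^\pm)+O(\tau)$. These bounds hold with derivatives at scale $r$.

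Finally, after dilation by $1/r$ the geometry is bounded, and the graph function has norm at most $Cr^{1/2}\|u\|_{2,3/2}$. The quadratic remainder gains a factor $r$ from this and loses a factor $r$ when we scale back. This gives the estimate for $\mathcal N$.
\end{proof}

\section{Jacobi operator}\label{sec3}

Near the waist $\{z=0\}$ of a neck, we expand functions in spherical harmonics on $S^{n-1}$ and speak of the $0$th, 1st and high modes. We impose two conditions on $u$.
\begin{itemize}
\item[(a)] On each waist, the $0$th and 1st modes of $u$ and of $\partial_zu$ vanish.
\item[(b)] On each bead, $\int_{S^n}\psi_b\,u\,\theta\,d\theta=0$.
\end{itemize}

\begin{prop}\label{linear}
Let $\e$ be small. For every admissible configuration and every $f\in C^{0,1/2}(S)$ there is a unique $(u,\alpha,\beta)$ satisfying (a), (b) and
\[
\mathcal Lu+Z(\alpha)+W(\beta)=f.
\]
Moreover $\|u\|_{2,3/2}+|\alpha|+|\beta|\leq C\|f\|_{0,-1/2}$.
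\end{prop}

\begin{proof}
Each neck carries $2(n+1)$ conditions and as many parameters. Each bead carries $n+1$ of each. So the problem is Fredholm of index zero, and it is enough to prove the estimate.

Suppose that the estimate fails. By the Schauder estimates at scale $r$, there is a sequence with $\e\to0$, $\|f\|_{0,-1/2}\to0$, $\|u\|_{2,3/2}\le C$ and
\[
\sup r^{-3/2}|u|+|\alpha|+|\beta|=1.
\]
We pass to subsequences freely.

\emph{The spheres.} Follow any sequence of beads. In the limit we get a function $u$ on $S^n$ minus finitely many points, with $|u|\leq r^{3/2}$ and
\[
(\Delta+n)\Big(u+\sum_i\chi_i\ip{\alpha_i}{\theta}\Big)+\psi\ip{\beta}{\theta}=0.
\]
The singularities are removable because $u$ is bounded. Integration against $\ip{\beta}{\theta}$ gives $\beta=0$. Hence $u+\sum\chi_i\ip{\alpha_i}{\theta}=\ip{c}{\theta}$ for some vector $c$. Since $\psi\chi_i=0$, condition (b) gives $c=0$. Then $\ip{\alpha_i}{\theta}=O(r^{3/2})$ near the $i$th puncture, so $\alpha_i=0$ and $u=0$.

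It follows that $|\alpha|+|\beta|\to0$. It also follows that $r(p)\to0$, where $p$ is a maximum point of $r^{-3/2}|u|$. Dilate the neck containing $p$ by $1/r(p)$ and divide $u$ by $r(p)^{3/2}$.

\emph{The intermediate regions.} If $r(p)/\lambda\to\infty$, we obtain a nonzero harmonic function on $\R^n\setminus\{0\}$ which is bounded by $|x'|^{3/2}$. It extends across the origin and is affine by Liouville's theorem. The bound at the origin then forces it to vanish, a contradiction.

\emph{The catenoids.} Otherwise we obtain a nonzero Jacobi field on a catenoid, with $|u|\leq r^{3/2}$. Its $0$th and 1st modes solve second order ODEs with zero Cauchy data by (a), so they vanish. In a mode $k\geq2$, solutions behave like $r^k$ or $r^{2-n-k}$ at each end, and the bound excludes $r^k$. Horizontal translations give the positive solution $r^{1-n}$ of the 1st mode equation. The quotient of a $k$th mode coefficient by $r^{1-n}$ tends to zero at both ends, and it solves an ODE whose zeroth order coefficient is negative. It vanishes by the maximum principle. This is again a contradiction.
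\end{proof}

\section{The existence of CMC hypersurfaces along a net}\label{sec4}

\subsection{A fixed point argument}\label{sub41}

By Lemma \ref{meancurv}, Proposition \ref{linear} and the contraction principle, the equation
\[
\mathcal Lu+Z(\alpha-\zeta)+W(\beta)=E+\mathcal N(u),
\]
together with (a) and (b), has a unique solution in a ball of fixed small radius. It satisfies
\begin{equation}\label{solved}
H(S_u)-n=Z(\alpha)+W(\beta),\qquad\|u\|_{2,3/2}+|\alpha-\zeta|+|\beta|\leq C\tau.
\end{equation}
Fix $\e$ and the graph. Since $S$ varies smoothly with the configuration, compactness and uniqueness show that $\alpha$, $\beta$ and $S_u$ (in $C^2$) vary continuously.

By Gauss' lemma the normal geodesics issuing from a waist are radial lines in the coordinates at $y_j$. So the waist of $S_u$ lies in $\{z=0\}$, where it bounds a disc $\Delta_j$. The two sheets of $S_u$ stay on their own sides of this hyperplane. For $r\leq2\lambda$ and for $r\geq r_0$ this follows from $C^1$-closeness to $S$ at scale $r$. In between it follows from
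\[
h_F\geq c(\lambda+r^2)\geq c\lambda^{1/4}r^{3/2}\gg\tau r^{3/2}.
\]
Thus the waists cut $S_u$ into embedded pieces $\Sigma_b$. Together with its discs, $\Sigma_b$ bounds a domain $\Omega_b$ which is $o(1)$-close to the unit ball about $x_b$. Domains of adjacent beads meet only along their common disc.

\subsection{The forces}\label{sub42}

Let $\eta$ be the unit conormal of $S_u$ along $\partial\Delta_j$, and let $\nu_j$ be the unit normal of $\Delta_j$, both pointing to $z>0$. For a vector field $X$ put
\[
\mathcal F_j(X)=\int_{\partial\Delta_j}\ip{X}{\eta}-n\int_{\Delta_j}\ip{X}{\nu_j}.
\]
Let $\omega=|S^{n-1}|$. Define $f_j^*\in T_{y_j}M$ by $\omega\ip{f_j^*}{c}=\mathcal F_j(c)$ for the fields $c$ which are constant in the coordinates at $y_j$. For the Euclidean neck this vector is $(\lambda^{n-1}-\lambda^n)v_j=f_j$. At scale $\lambda$, both $u$ and the change of metric are $O(\tau)$ in $C^1$. Hence
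\begin{equation}\label{flux}
f_j^*=f_j+O(t\tau),\qquad\mathcal F_j(X)=\omega\ip{f_j^*}{X(y_j)}+O(t\lambda\sup|\partial X|).
\end{equation}
The divergence theorem on $\Sigma_b$ and on $\Omega_b$ gives
\begin{equation}\label{first}
\int_{\Sigma_b}\dv_\Sigma X-n\int_{\Omega_b}\dv X=\int_{\Sigma_b}(H(S_u)-n)\ip{X}{\nu}+\sum_j\pm\mathcal F_j(X).
\end{equation}
Here $\nu$ is the normal of $S_u$, the sum is over the necks at $b$, and the sign is $+$ when $b=j^-$.

For $c\in T_{x_b}M$, let $X_c$ be the constant field in normal coordinates at $x_b$. Define $R_b\in T_{x_b}M$ by
\[
\omega\ip{R_b}{c}=-\int_{\Sigma_b}(H(S_u)-n)\ip{X_c}{\nu}.
\]
Since $\nabla X_c=O(\e^2|c|)$, the last two formulas yield
\begin{equation}\label{balance}
R_b=\sum_j\pm Pf_j^*+O(\e^2).
\end{equation}
The same vector $f_j^*$ occurs for both beads of a neck. For this reason the errors in (\ref{flux}) will not accumulate along a chain. Finally, the matrix $\int\psi_b\,\theta\otimes\theta$ is uniformly positive definite, so
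\begin{equation}\label{betaR}
|\beta_b|\leq C|R_b|\qquad\text{if }\alpha=0.
\end{equation}

\subsection{A degree argument}

Let $\Gamma$ be as in Theorem \ref{rigorous}(2). Add vertices so that the edges have no conjugate points, and parametrize each edge by $\gamma_e:[0,1]\to M$ with constant speed. Quantities attached to $\Gamma$ are measured in $g$.

\begin{lem}\label{algebra}
Let $D$ be diagonal matrices, indexed by the edges, which converge to a positive definite one as $\e\to0$. For small $\e$, all $\xi\perp\kk$ and all $\kappa=(\kappa_e)$,
\[
|\xi|+a|\kappa|\leq C\big(|B\xi-aD\kappa|+|B^T\kappa+Q\xi|\big).
\]
\end{lem}

\begin{proof}
Otherwise there is a sequence with $|\xi|+a|\kappa|=1$ along which both terms on the right tend to $0$. Let $(\xi,a\kappa,D)\to(\xi_0,\kappa_0,D_0)$. Then $B\xi_0=D_0\kappa_0$ and $B^T\kappa_0=0$. So $\ip{D_0\kappa_0}{\kappa_0}=0$, which gives $\kappa_0=0$ and $\xi_0\in\ker B$. Pairing $B^T\kappa+Q\xi$ with $\ker B$, we see that $\xi_0$ lies in the null space of $Q|_{\ker B}$. Hence $\xi_0\in\kk\cap\kk^\perp=0$, a contradiction.
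\end{proof}

Choose integers $N_e$ with $L_e/(2\e N_e)=1+a(tw_e)+O(\e)$. This is possible for every small $\e$. Put
\[
\ell_e(w)=\frac{L_e}{2\e N_e}+a\big(w^{1/(n-1)}-w_e^{1/(n-1)}\big),\qquad\Lambda_e(w)=2\e N_e\,\ell_e(w).
\]
Then $\Lambda_e(w_e)=L_e$, and $\ell_e(w)=1+a(tw)+o(a)$ by (\ref{scales}).

We use the graph obtained by dividing each edge $e$ into $N_e$ necks, numbered $j=1,\dots,N_e$. For a neck on $e$ put
\[
p_j=\frac{f_j}{\e t},\qquad\hat\zeta_j^\pm=\log_{y_j}x_{j^\pm}\mp\ell_e(F_j/t)v_j=\zeta_j^\pm+o(a).
\]
The $g$-length of $p_j$ is $F_j/t$. For a small fixed $\delta>0$, let $\mathcal U$ be the set of configurations with the following properties.
\begin{itemize}
\item The beads at the vertices are $x_v=\exp_v\xi_v$, with $\xi\perp\kk$ and $|\xi|<\delta a$.
\item $|\hat\zeta_j^\pm|<a/2$ for all $j$.
\item The point $(y_j,p_j)\in TM$ is at $g$-distance less than $\delta$ from the value of $(\gamma_e,w_eT_e)$ at $(j-\frac12)/N_e$.
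\end{itemize}
This is a relatively compact open subset of a finite-dimensional manifold. Its closure consists of admissible configurations.

For $s\in[0,1]$ put $R_b^s=(1-s)\sum_j\pm Pf_j+sR_b$, and consider the system
\begin{equation}\label{system}
\begin{cases}
(1-s)\hat\zeta_j^\pm+s\alpha_j^\pm=0&\text{for every neck},\\
R_b^s=0&\text{for every bead which is not a vertex},\\
(PR_v^s)_v\in\kk.
\end{cases}
\end{equation}
In the last line we transport back to the vertices of $\Gamma$. The system expresses the vanishing of a continuous section of a vector bundle of rank $\dim\mathcal U$.

\paragraph{Step 1. There is no solution on $\partial\mathcal U$.}

Take a solution in $\overline{\mathcal U}$. Since $\alpha=\hat\zeta+o(a)$ by (\ref{solved}), the first line gives $\hat\zeta=o(a)$.

Let $c_e$ be the broken geodesic through the successive points $x_b,y_j$ of the edge $e$. By (\ref{balance}), the vectors $((1-s)f_j+sf_j^*)/(\e t)$ are parallel along $c_e$ up to a jump $O(\e^2/t)$ at each bead. There are $O(1/\e)$ beads, so the jumps add up to $O(t)$. By (\ref{flux}) there is a parallel field $p$ along $c_e$ with $p_j=p+o(a)$ for all $j$. Write $|p|_g=w_e+\kappa_e$, so that $|\kappa_e|\leq C\delta$.

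Parametrize $c_e$ on $[0,1]$, giving the same time to each of its $2N_e$ segments. Since $\hat\zeta=o(a)$,
\begin{equation}\label{velocity}
\dot c_e=\Lambda_e(w_e+\kappa_e)\frac{p}{|p|_g}+o(a).
\end{equation}
The first term on the right is parallel. By Gronwall's inequality, $c_e$ and this term are within $o(a)$ of a geodesic and its velocity. The initial data of that geodesic are $C\delta$-close to those of $\gamma_e$, and the ends of $e$ are not conjugate. So it is within $o(a)$, in $C^1$, of the geodesic near $e$ which joins the displaced vertices. Comparing speeds, and using the last line of (\ref{system}), we get
\begin{equation}\label{reduced}
L_e(\xi)=\Lambda_e(w_e+\kappa_e)+o(a),\qquad\sum_e(w_e+\kappa_e)P\nabla L_e(\xi)\in\kk+o(a).
\end{equation}
Here $\nabla L_e$ is the gradient with respect to the displaced vertices.

Let $D=\operatorname{diag}(\Lambda_e'(w_e)/a)$, which has a positive definite limit. The vector $B^T\kappa+Q\xi$ is orthogonal to $\kk$. So Taylor's formula turns (\ref{reduced}) into
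\[
|B\xi-aD\kappa|+|B^T\kappa+Q\xi|\leq o(a)+C\delta(|\xi|+a|\kappa|).
\]
For small $\delta$, Lemma \ref{algebra} gives $\xi=o(a)$ and $\kappa=o(1)$. Hence all the inequalities defining $\mathcal U$ are strict when $\e$ is small.

\paragraph{Step 2. The degree is odd.}

When $s=0$, the terms $o(a)$ in Step 1 are absent. So $\xi=0$ and $\kappa=0$, and the only solution consists of equally spaced beads on $\Gamma$, with $p_j=w_eT_e$.

This zero is nondegenerate. Indeed, the first two lines of (\ref{system}) can be solved successively, by local diffeomorphisms. They express each chain in terms of its first bead and the initial value of $p$. As the ends of $e$ are not conjugate, what remains is (\ref{reduced}) without error terms. Its linearization is injective by Lemma \ref{algebra}.

By homotopy invariance of the degree modulo $2$, the system has a solution for $s=1$.

\paragraph{Step 3. The Killing fields.}

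For this solution $\alpha=0$. By (\ref{betaR}), $\beta_b=0$ except possibly at the vertices. Let $R=(R_v)_v$, and let $Y$ be the chosen Killing field extending $(PR_v)_v\in\kk$. On $\Sigma_v$ we have $Y=X_{R_v}+o(|R|)$.

Sum (\ref{first}) over all beads, with $X=Y$. The left sides vanish and the terms $\mathcal F_j$ cancel. Using (\ref{betaR}) again, we find
\[
0=\int_{S_u}(H(S_u)-n)\ip{Y}{\nu}=-\omega\sum_v|R_v|^2+o(|R|^2).
\]
Hence $R=0$ and $\beta=0$. So $\Sigma_H=S_u$ has constant mean curvature $H$ in the metric $g$. It is connected, and it is smooth by elliptic regularity.

\subsection{Embeddedness and the limit}

By Step 1, $c_e\to\gamma_e$ and $\dot c_e\to\dot\gamma_e$ uniformly. Hence $\Sigma_H\to\Gamma$.

Consider two non-adjacent beads which converge to the same point of $\Gamma$. If they are $i\geq2$ steps apart on one chain, their distance is $(2+o(1))i$. Otherwise they are $i\geq1$ and $i'\geq1$ steps from a common vertex, in directions $T\neq T'$. Their distance is then $(2+o(1))|iT-i'T'|$, and
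\[
|iT-i'T'|^2=(i-i')^2+ii'|T-T'|^2\geq|T-T'|^2>1
\]
by the angle condition. So non-adjacent beads are at distance at least $2+c$, with $c>0$ fixed, and their domains $\Omega_b$ are disjoint. Together with Subsection \ref{sub41}, this shows that $\Sigma_H$ is embedded and bounds the union of the $\Omega_b$.

Each $\Sigma_b$ has area $|S^n|+o(1)$, and consecutive beads are at $g$-distance $(2+o(1))\e$. So the normalized area measure tends to $\mu_\Gamma$.

Let $\|A\|_{C^1(g)}\leq1$, and let $\hat A$ be the endomorphism associated with $A$ by $g$. Apply (\ref{first}) to the field $X=\hat A(x_b)x$, in normal coordinates at $x_b$. We have $\nabla X=\hat A+O(\e)$ and $\e=o(t)$. So (\ref{flux}) gives
\[
\int_{\Sigma_b}\tr_\Sigma\hat A-n\int_{\Omega_b}\tr\hat A=\omega\sum_jF_j\ip{\hat Av_j}{v_j}+o(t).
\]
We sum over the beads and return to the metric $g$. Each neck is counted twice, and $2\e N_e\to L_e$. Hence
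\[
\mathcal T_{\Sigma_H}(A)=\omega t\e^{n-1}\Big(\sum_ew_e\int_eA(T,T)+o(1)\Big),
\]
uniformly in $A$. This proves Theorem \ref{rigorous}(2) and Theorem \ref{netthm}.

\section{The construction of nets}\label{sec5}

From now on only the metric $g$ is used. We call a net \emph{taut} if it is stable, all its vertices have valence at least three, and its closed edges have no conjugate points.

For a stable net whose edges have no conjugate points, consider the energy
\begin{equation}\label{energy}
\mathcal E(\xi)=\sum_e\varphi_e(L_e(\xi)),\qquad\varphi_e(L)=w_eL+\tfrac k2(L-L_e)^2.
\end{equation}
It is critical at $0$, with Hessian $Q+kB^TB$. We fix $k$ so large that this is positive definite on $\kk^\perp$.

Conversely, take an embedded graph whose geodesic edges have no conjugate points, and an energy which is a sum of functions of the edge lengths with positive derivatives. Suppose that, on a slice complementary to some space of Killing fields, the energy is critical and has positive definite Hessian. Then \emph{the graph is a stable net}, with those derivatives as weights. Indeed, invariance under isometries shows that the energy is critical in all directions, and that the Killing directions are in the kernel of its Hessian. On $\ker B$ this Hessian equals $Q$.

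\subsection{Replacing the vertices}

A \emph{pattern} is a finite connected graph embedded in a Euclidean space, made of segments and rays with positive weights. It is required to be balanced and to have valence at least three at each vertex.

Let $\Gamma$ be taut, and let an integer $m_e\geq1$ be given for each edge. Suppose that for each vertex $v$ we have a pattern in $T_vM$ with the following rays and no others: for each end of an edge $e$ at $v$, there are $m_e$ rays with direction $T_e$ and weight $w_e/m_e$. Match the rays at the two ends of $e$ bijectively. To each matched pair associate the normal Jacobi field $J$ along $e$ whose end values are the normal components of the initial points of the two rays.

\begin{lem}\label{insert}
Assume that on each edge these $m_e$ Jacobi fields take distinct values at every point. For small $s>0$ there is a taut net $\Gamma_s$ in which each edge $e$ is replaced by $m_e$ strands, and each vertex by a cluster which converges to its pattern after dilation by $1/s$. As $s\to0$, we have $\Gamma_s\to\Gamma$ and $\sigma_{\Gamma_s}\to\sigma_\Gamma$, and the angles converge to those of the patterns. In Fermi coordinates along $e$, the strands are graphs of $s(J_*+J)+o(s)$ in $C^1$, where $J_*$ is common to all of them.
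\end{lem}

\begin{proof}
Let $z_i^0$ be the vertices of the patterns. We let them vary to points $z_i$, keeping one vertex of each pattern fixed. Place the vertex $i$ of the pattern at $v$ at the point $\exp_{x_v}(sPz_i)$, where $x_v=\exp_v\xi_v$ and $\xi\perp\kk$.

Give each strand of $e$ the energy $\varphi_e(L)/m_e$, where $L$ is its length. Give a segment $ii'$ of a pattern the energy $w_{ii'}L^2/(2s|z_i^0-z_{i'}^0|)$. The total energy is $\mathcal E(\xi)+sG(\xi,z,s)$, where $G$ is smooth up to $s=0$ and
\[
G(0,z,0)=\sum_{ii'}\frac{w_{ii'}|z_i-z_{i'}|^2}{2|z_i^0-z_{i'}^0|}-\sum_{\text{rays}}\frac{w_e}{m_e}\ip{z_i}{T_e}.
\]
In the last sum $z_i$ is the initial point of the ray. This function is critical at $z^0$ because the patterns are balanced. Its Hessian is positive definite because they are connected.

The system $\partial_\xi(\mathcal E+sG)=0$, $\partial_zG=0$ has an invertible block triangular linearization at $(0,z^0,0)$. So it has a solution which depends smoothly on $s$. At this solution the Hessian of the total energy is
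\[
\begin{pmatrix}\operatorname{Hess}\mathcal E(0)+O(s)&O(s)\\O(s)&s\,\partial_z^2G(0,z^0,0)+O(s^2)\end{pmatrix},
\]
which is positive definite for small $s>0$. The convergence statements follow from the smooth dependence on $s$. The field $J_*$ comes from $\xi'(0)$.

It remains to check that the graph is embedded. Within distance $O(s)$ of a vertex this holds because the pattern is embedded. Strands of different edges, or the two ends of a loop, cannot meet elsewhere, since they are $O(s)$-close to $\Gamma$ in $C^1$. Strands running along the same edge are disjoint by the assumption on the Jacobi fields. By the observation after (\ref{energy}), $\Gamma_s$ is taut.
\end{proof}

\subsection{The angles and the length measure}

\begin{lem}\label{voronoi}
Let $T_1,T_2,T_3$ be distinct unit vectors with $\sum w_iT_i=0$, where $w_i>0$. Put $m_i=\lceil Nw_i\rceil$. For all large $N$ there is a pattern, in the plane spanned by the $T_i$, all of whose angles exceed $\pi/3$. Its rays are, for each $i$, exactly $m_i$ equally spaced rays with direction $T_i$ and weight $w_i/m_i$.
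\end{lem}

The pattern is a Voronoi diagram. The proof is in Appendix \ref{appB}.

\begin{prop}\label{taut}
If $\Gamma$ is taut and $\mu$ is any probability measure on $\Gamma$, then $(\Gamma,\mu,\sigma_\Gamma)$ is attainable.
\end{prop}

\begin{proof}
We modify $\Gamma$ finitely many times. Each modification changes the set and the tension as little as we wish. Since attainable triples form a closed set, it is enough to reach a stable net whose angles exceed $\pi/3$ and whose length measure is close to $\mu$.

\emph{Step 1. Valence three.} At a vertex of valence at least four, choose directions $T_1,T_2$ which make the smallest angle, and put $f=w_1T_1+w_2T_2\neq0$. Take the pattern consisting of the segment $[0,f]$ with weight $|f|$, the rays $T_1,T_2$ starting at $f$, and the other rays starting at $0$. It is balanced. It is embedded because no other direction lies in the cone spanned by $T_1$ and $T_2$.

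Apply Lemma \ref{insert} with all $m_e=1$, using at the other vertices the stars of their tangent rays. After finitely many such steps all vertices have valence three.

\emph{Step 2. No loops.} At each vertex use the triangle with corners $T_1,T_2,T_3$. Attach the ray $T_i$ at the corner $T_i$, and give the side $T_iT_j$ the weight $w_iw_j|T_i-T_j|/(w_1+w_2+w_3)$. This is a pattern, since $\sum w_iT_i=0$. After Lemma \ref{insert} the two ends of every edge are different vertices.

We may now assume that $\mu=\sum\mu_i\delta_{q_i}$ is a finite sum, where the $q_i$ are distinct interior points of edges.

\emph{Step 3. Large angles.} Use the patterns of Lemma \ref{voronoi} with the same large $N$ at all vertices. Then $m_e=\lceil Nw_e\rceil\geq2$ agrees at the two ends of $e$. Number the vertices, and dilate the $i$th pattern by $\vartheta^i$, where $\vartheta>0$ is small. This does not affect the weights or the balance.

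Parametrize $e$ by $l\in[0,L_e]$, starting from the end with the larger pattern. Let $\nu_0,\nu_1$ be unit normals to $e$ in the planes of the two patterns. Let $J_0,J_1$ be the Jacobi fields with end values $(\nu_0,0)$ and $(0,\nu_1)$. Match the rays either in the same order or in the opposite order. The difference of the Jacobi fields of two strands is then a nonzero multiple of $J_0\pm\vartheta^iJ_1$, for some $i\geq1$, and we can choose the sign.

There are no conjugate points, so $J_0\neq0$ on $[0,L_e)$. Near $l=L_e$,
\[
J_0\pm\vartheta^iJ_1=-(L_e-l)J_0'(L_e)\pm\vartheta^i\nu_1+O\big((L_e-l)(L_e-l+\vartheta^i)\big),
\]
where $J_0'(L_e)\neq0$. Choose the sign so that the first two terms have nonnegative inner product. Their sum then has length at least $c(L_e-l+\vartheta^i)$. So for small $\vartheta$ the difference vanishes nowhere. Lemma \ref{insert} gives a taut net $\Gamma_s$ whose angles exceed $\pi/3$.

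\emph{Step 4. The rungs.} At $q_i$ choose two strands whose Jacobi fields are closest to each other there. For each point of $e$ near $q_i$, join the two points of these strands which lie above it by a short geodesic. We call this geodesic a rung.

Fix a small $s$. The rungs meet the two strands at angles close to $\pi/2$. By the choice of the pair they meet no other strand. Over a short interval around $q_i$ they sweep out an embedded strip, so they are pairwise disjoint and have almost the same length. Select finitely many of them near each $q_i$, with total length $\mu_iN'+O(1)$. For large $N'$, the normalized length measure of the enlarged graph is close to $\mu$.

Make the ends of the selected rungs vertices of $\Gamma_s$, and let $\mathcal E$ be the energy (\ref{energy}) of this subdivided stable net. Add to it $\varrho$ times the total length of the rungs. For small $\varrho>0$, the implicit function theorem gives a nearby critical point on $\kk^\perp$ with positive definite Hessian. This is a stable net, in which the rungs have weight $\varrho$. Its angles exceed $\pi/3$, and its tension tends to $\sigma_{\Gamma_s}$ as $\varrho\to0$. Theorem \ref{rigorous}(2) applies to it.
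\end{proof}

\subsection{The approximation of a tension and the last step of the proof}

Fix $h>0$ smaller than half the injectivity radius. For $0<d(p,q)<h$, let $dL_{pq}(X)$ be the first variation of $d(p,q)$ when $p$ and $q$ move with velocities $X(p)$ and $X(q)$. We call such pairs \emph{short}.

\begin{lem}\label{korn}
There are $\rho_0,C>0$ such that the following hold for every finite $\rho_0$-dense set $\mathcal P\subset M$.
\begin{enumerate}
\item For every $X\in\bigoplus_{p\in\mathcal P}T_pM$ there is a Killing field $Y$ with
\[
\max_{\mathcal P}|X-Y|\leq C\max_{pq\text{ short}}\big(dL_{pq}(X)\big)_+.
\]
\item If $b\in\bigoplus T_pM$ is orthogonal to the Killing fields, then $b=\sum c_{pq}\nabla L_{pq}$, where the sum is over short pairs, $c_{pq}\geq0$ and $\sum c_{pq}\leq C\sum_p|b_p|$.
\end{enumerate}
\end{lem}

The proof is in Appendix \ref{appC}. The point is that $C$ does not grow when $\mathcal P$ gets finer.

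\begin{prop}\label{dense}
For every tension $\sigma$ there are taut nets $\Gamma_k$ with $\Gamma_k\to M$ and $\sigma_{\Gamma_k}\to\sigma$.
\end{prop}

\begin{proof}
For a weighted family of segments, we call the gradient of the weighted length with respect to the end points its \emph{load}. We first approximate $\sigma$ by a finite family with small load.

\emph{Step 1. Smoothing.} Let $V$ represent $\sigma$. Let $k(x,y)\geq0$ be a standard mollifier of width $\delta$ which depends only on $d(x,y)$. With $P$ the transport from $x$ to $y$, put
\[
\sigma_\delta(y)=\delta g^{-1}+\int k(x,y)\,Pv\otimes Pv\,dV(x,v).
\]
This tensor is smooth and positive definite, and it converges weakly to $\sigma$. On the support of $k$ the covariant derivatives of $P$ are $O(\delta)$. The first variation of the distance gives $\ip{\nabla_yk}{Pv}=-\ip{\nabla_xk}{v}$. Hence, for a unit vector $c\in T_yM$ and the field $X(x)=k(x,y)P^{-1}c$,
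\[
\ip{\dv\sigma_\delta(y)}{c}=-\int\ip{\nabla_vX}{v}\,dV+O(\delta)\int k\,dV.
\]
The first integral vanishes. So $\|\dv\sigma_\delta\|_{L^1}=O(\delta)$.

\emph{Step 2. Segments.} Using a partition of unity, write $\sigma_\delta$ as a finite sum $\sum U_i\otimes U_i$ with smooth vector fields $U_i$. Let $\phi_i^\ell(x)=\exp_x(\ell U_i(x))$. Take the segments from $x$ to $\phi_i^\ell(x)$, with weights $\ell^{-2}d(x,\phi_i^\ell(x))\,dx$. As $\ell\to0$, the weighted integral of $A(T,T)$ over these segments tends to $\int\ip{\sigma_\delta}{A}$. Their load is the vector field $b_\ell$ defined by
\[
\int\ip{b_\ell}{X}=\frac1\ell\sum_i\int\big(\ip{X\circ\phi_i^\ell}{\partial_\ell\phi_i^\ell}-\ip{X}{U_i}\big)\,dx.
\]
For small $\ell$ the maps $\phi_i^\ell$ are diffeomorphisms. A change of variables shows that $\ell b_\ell$ is smooth in $(\ell,x)$ and vanishes at $\ell=0$. So $b_\ell$ converges uniformly, and the formula identifies the limit as $-\dv\sigma_\delta$. Fix a small $\ell$ with $\|b_\ell\|_{L^1}=O(\delta)$.

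\emph{Step 3. A finite graph.} Choose a finite $\rho$-dense set $\mathcal P$ such that the segments joining its short pairs meet only at common end points. This can be done one point at a time. A new point only has to avoid the geodesics through an old point and a nearby different point of the old graph. These fill a set of dimension at most $2<n+1$.

Move the ends of each segment of Step 2 to nearest points $p,q\in\mathcal P$, and give the new segment the weight $\ell^{-2}d(p,q)\,dx$. The resulting finite family has a load $b$ with
\[
\sum_p|b_p|\leq\|b_\ell\|_{L^1}+O(\rho/\ell^2).
\]
Take $\rho$ very small, and then add a very small positive weight to every short pair. We still have $\sum|b_p|=O(\delta)$, and the family is still close to $\sigma$.

\emph{Step 4. Balancing.} A load is always orthogonal to the Killing fields. By Lemma \ref{korn}(2), applied to $-b$, we can cancel it by adding nonnegative weights of total size $O(\delta)$. We obtain a net whose edges are all the short pairs. For small $\rho$ it is connected, has valence at least three and is close to $M$. Its tension is close to $\sigma$. By Lemma \ref{korn}(1) we have $\ker B=\kk$, so the net is taut.
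\end{proof}

Given $\mu$ and $\sigma$, take these nets $\Gamma_k$ and probability measures $\mu_k$ on $\Gamma_k$ with $\mu_k\to\mu$. The triples $(\Gamma_k,\mu_k,\sigma_{\Gamma_k})$ are attainable by Proposition \ref{taut}. Hence so is their limit $(M,\mu,\sigma)$. This proves Theorem \ref{rigorous}(1) and Theorem \ref{main}.

\section{Limit sets which are not minimal}\label{sec6}

\subsection{Negative curvature}

We prove Theorem \ref{rigorous}(3) and Theorem \ref{negthm}. Let $M$ have negative sectional curvature.

\paragraph{Nets.}

Let $\Gamma$ be a net which is not a simple closed geodesic, and erase its vertices of valence two. There are no conjugate points, and $I\geq0$. If $I(X)=0$, then $X$ is parallel and tangent along each edge. It therefore vanishes at the vertices, and hence everywhere. So $\Gamma$ is taut, and Proposition \ref{taut} applies.

\paragraph{Harmonic maps.}

Let $f:M'\to M$ be harmonic, with rank at least two everywhere. The set of tensions is compact and attainable triples form a closed set. So it is enough to approximate $f(M')$ by nets which are not simple closed geodesics.

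For small $\ell$, divide $M'$ into finitely many Borel sets $C_p\ni p$ of positive volume and diameter at most $\ell^3$. Let $c_{pq}$ be the Liouville measure of
\[
\{(x,v)\in TM':x\in C_p,\ |v|<\ell,\ \exp_xv\in C_q\}.
\]
Then $c_{pq}=c_{qp}$, and the pairs with $c_{pq}>0$ form a connected graph. For fixed $p$, write $\operatorname{av}$ for the average over $q$ with weights $c_{pq}$, and put $X_q=\log_{f(p)}f(q)$. Taylor's formula, harmonicity and the rank condition give
\begin{equation}\label{av}
|X_q|\leq C\ell,\qquad\operatorname{av}X_q=O(\ell^3),\qquad\operatorname{av}|X_q\wedge e|^2\geq c\ell^2
\end{equation}
for every unit vector $e\in T_{f(p)}M$.

The map $f$ determines a piecewise geodesic map from the graph to $M$. Minimize $\sum c_{pq}L_{pq}^2$ in its homotopy class, where $L_{pq}$ is the length of the image of the edge $pq$. A minimizer exists by compactness. Let $y_p$ be its vertices, and let $u_p$ be the length of the geodesic from $f(p)$ to $y_p$ given by the homotopy. We claim that $u=\max u_p\to0$ as $\ell\to0$.

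Suppose instead that $u=u_p\geq\delta>0$ along a sequence. Work in the universal cover. Let $Y_q$ be the initial vectors of the edges at $y_p$, parametrized on $[0,1]$. Minimality gives $\operatorname{av}Y_q=0$, and $|Y_q|\leq2u+C\ell\leq3u$. The functions
\[
\phi_q(s)=d\big(\exp_{f(p)}sX_q,\ \exp_{y_p}sY_q\big)
\]
are convex. They satisfy $\phi_q(1)=u_q\leq\phi_q(0)$ and $\operatorname{av}\phi_q'(0)=O(\ell^3)$.

Let $\vartheta$ be small and $s\leq\vartheta$. The connecting geodesic has length at least $\delta/2$. By comparison, its initial direction differs from the initial direction $e$ at $s=0$ by $O(\vartheta)+o(1)$, where the first term does not depend on $\delta$. In negative curvature the second variation formula therefore gives
\[
\phi_q''(s)\geq c(\delta)\big(|X_q\wedge e|^2-C(\vartheta+o(1))\ell^2\big).
\]
Fix $\vartheta$ so small that, by (\ref{av}), the average of the right side is at least $c'\ell^2$. Using convexity for $s\geq\vartheta$, we obtain
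\[
0\geq\operatorname{av}\big(\phi_q(1)-\phi_q(0)\big)\geq c''\ell^2-C\ell^3.
\]
This is false for small $\ell$, and the claim follows.

Thus all edges become short, and the image of the graph converges to $f(M')$. Give the edges the weights $c_{pq}L_{pq}$, add the weights where edges overlap, and make crossings into vertices. The image is then a net.

For small $\ell$ it is not a simple closed geodesic. Otherwise the connected part of the graph lying over a fixed small ball of $M'$ would lift into one geodesic line. In the limit $f$ would have rank at most one on that ball. This proves Theorem \ref{rigorous}(3).

\paragraph{A non-minimal example.}

Take a closed hyperbolic $3$-manifold containing a closed, embedded, orientable, two-sided, totally geodesic surface $K$, with induced metric $g_K$. Let $q\neq0$ be the real part of a small holomorphic quadratic differential. The tensor $\varsigma=g_K+q$ is positive definite and divergence free. The tensor $A_0=q-\frac12|q|^2g_K$ satisfies $\ip{\varsigma}{A_0}=0$ and $\tr A_0=-|q|^2$.

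Let $z$ be the signed distance to $K$, and add $szA_0$, cut off away from $K$, to the metric. For small $s\neq0$ the curvature is still negative. The surface $K$ keeps its induced metric, and its second fundamental form is a nonzero multiple of $A_0$. So $K$ is not minimal.

Regard $\varsigma$ as a contravariant tensor, and give $K\times S^1$ the metric $\varsigma^{-1}+\det(\varsigma)\,d\theta^2$. The tension field of the projection $K\times S^1\to K\subset M$ has tangential part $\dv\varsigma=0$. Its normal part is proportional to $\ip{\varsigma}{A_0}=0$. So $K$ is the image of a harmonic map of rank two. This completes the proof of Theorem \ref{negthm}.

\subsection{The proof of Proposition \ref{MPprop}}

Use coordinates $(x,y)\in\R^2/\mathbb Z^2$ and $z\in T^{n-1}$. Take a metric which for small $|z|$ is
\[
A_1\,dx^2+A_2\,dy^2+|dz|^2,\qquad A_1=1+2z_1+|z|^2,\quad A_2=2-2z_1.
\]
The torus $K=\{z=0\}$ is not minimal, since $\partial_{z_1}\log(A_1A_2)=1$ along it.

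For $m$ near $1$, the Killing field $\partial_x+m\partial_y$ has length $\ell=(A_1+m^2A_2)^{1/2}$. As a function of $z$, this has a nondegenerate critical point $z^m=(m^2-1,0,\dots,0)$. Lift $(x,y)$ to $\R^2$ and divide by the flow of the field. The quotient has coordinates $(z,s)$, where $s=y-mx$, and metric $|dz|^2+A_1A_2\ell^{-2}ds^2$. A hypersurface $S$ of the quotient lifts to one of mean curvature $H_S+\partial_\nu\log\ell$.

We now argue as in \cite{Ye}. Let $S=\{\exp_{(c,0)}(\rho(1+v(\theta))\theta):\theta\in S^{n-1}\}$, where $v$ is even under $s\mapsto-s$ and orthogonal to the linear functions. The expression
\[
\rho(H_S+\partial_\nu\log\ell)-(n-1)
\]
extends smoothly across $\rho=0$. At $v=0$ it equals $\rho\ip{\nabla\log\ell(c)}{\theta}+O(\rho^2)$. Its linearization in $v$ at $\rho=0$, $v=0$ is $-(\Delta+n-1)$.

By the implicit function theorem we can make it linear in $\theta$, with $v=O(\rho^2)$. After division by $\rho$, the remaining equation is $\nabla_z\log\ell(c)+O(\rho)=0$. It has a unique smooth solution $c(\rho,m)$ with $c(0,m)=z^m$. The symmetry $(\rho,\theta)\mapsto(-\rho,-\theta)$ shows that $c$ is even in $\rho$. Hence the spheres $S$ move with normal speed $1+O(\rho)$ as $\rho$ increases. They form a foliation for $0<\rho<\rho_1$, where $\rho_1$ does not depend on $m$. Their lifts have mean curvature $(n-1)/\rho$ and principal curvatures $O(1/\rho)$.

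Take $q=4^k$ with $k$ large, $m=1+1/q$, and $\rho\in(c_1/q,2c_1/q)$ with $c_1$ small. On the torus the orbits are closed, and $s$ is defined modulo $1/q$. So the lift descends to an embedded $\Sigma_\rho\cong S^{n-1}\times S^1$, whose Hausdorff distance to $K$ is $O(1/q)=O(\rho)$. It lies in $\{1/q<z_1<3/q\}$, so leaves with different $k$ are disjoint as well. \qed

\appendix

\section{The proof of Lemma \ref{neck}}\label{appA}

After dilation by $1/\lambda$, the last term of (\ref{ode}) is multiplied by $\lambda$. This gives the convergence to the catenoid, and in particular $h_F(2\lambda)\sim c\lambda$.

For $2\lambda\leq r\leq5r_0$ put $q=Fr^{1-n}$. Then $q\leq(\lambda/r)^{n-1}$ and $r+q\leq3/5$. Hence
\[
r\leq h_F'=\Phi(r+q),\qquad|r^{k-1}h_F^{(k)}|\leq C_k(r+q)\quad(k\geq1).
\]
This proves the first item. The second follows from $h_F'=\Phi(r)+O(F)$ on $[r_0,5r_0]$.

For the third item write
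\[
a(F)=h_F(2\lambda)+\int_{2\lambda}^{r_0}\big(\Phi(r+q)-\Phi(r)\big)\,dr+O(\lambda^2).
\]
The integrand is $q(1+O(r^2+q^2))$. If $n=2$, we get $a(F)=F\log(1/F)+O(F)$. If $n\geq3$, substitute $r=\lambda s$. Dominated convergence gives $a(F)/\lambda\to\int_1^\infty\Phi(s^{1-n})\,ds\in(0,\infty)$, and $\lambda\sim F^{1/(n-1)}$. \qed

\section{The proof of Lemma \ref{voronoi}}\label{appB}

Let $\triangle$ be a closed triangle with outer normals $T_i$ and side lengths $w_i$. Divide the $i$th side into $m_i$ equal segments of length $h_i=w_i/m_i$, and put $h=\min h_i$. Note that $Nh_i\to1$. Call the division points, including the corners, \emph{sites}. Add further sites in $\triangle$, each at distance at least $h$ from all previous ones, for as long as possible. The added sites are interior points. In the end every point of $\triangle$ is at distance less than $h$ from a site.

Take the Voronoi diagram of the sites in the whole plane. Give the edge between the cells of $p$ and $q$ the weight $|p-q|$. The diagram is connected because the sites are not collinear. The forces at a vertex are the sides, rotated by $\pi/2$, of the polygon formed by its nearest sites. So the diagram is balanced. Its rays lie on the bisectors of the boundary segments, so they are the required ones. It remains to estimate the angles.

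\emph{The closed disc having a boundary segment $[p,p']$ as diameter contains no other site.} Every point of this disc is within $h_i/\sqrt2<h$ of $p$ or $p'$, which excludes the added sites. A site on another side could lie in the disc only within distance $O(h)$ of a corner. After dilation by $N$ about that corner, the boundary sites converge to the points at integer distance from it. The disc with diameter $[k,k+1]$ lies in $\{k<|x|<k+1\}$, apart from the two ends of the diameter. So the assertion holds for large $N$.

\emph{Every Voronoi vertex lies in $\triangle$.} Let $c\notin\triangle$, and let $c^*\in[p,p']$ be the point of $\triangle$ nearest to $c$. If $c^*$ is a corner, it is the only nearest site. Otherwise
\[
|c-q|^2\geq|c-c^*|^2+|c^*-q|^2
\]
for all sites $q$, with equality for $p$ and $p'$. By the previous paragraph, every other site is strictly farther from $c^*$ than the nearer of $p,p'$. So $c$ has at most two nearest sites.

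Hence the nearest sites of a Voronoi vertex lie on a circle of radius less than $h$. If $p,q,p'$ are consecutive on this circle, the angle between the corresponding consecutive edges is $\pi-\angle pqp'$. We must show that $\angle pqp'<2\pi/3$.

If $|p-q|\geq h$ and $|q-p'|\geq h$, then both arcs $pq$ and $qp'$ exceed $\pi/3$. The inscribed angle theorem gives the result.

Otherwise, say, $|p-q|<h$. Then $p$ and $q$ are not corners, and they lie on different sides, within $O(h)$ of the common corner $o$. The angle $\phi$ at $o$ is less than $\pi/3$, for otherwise $|p-q|\geq\min(|p-o|,|q-o|)\geq h$. After dilation by $N$, their distances to $o$ are close to integers $k,l\geq1$ with
\[
(k-l)^2+2kl(1-\cos\phi)\leq1.
\]
So $k=l$. The segment $pq$ therefore meets the side containing $q$ at angles $\pi/2\pm\phi/2+o(1)$, both less than $2\pi/3$. Since $p'\in\triangle$, the angle $\angle pqp'$ is at most the larger of these. \qed

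\section{The proof of Lemma \ref{korn}}\label{appC}

Suppose that the first item fails. Then there are $1/k$-dense sets $\mathcal P_k$ and fields $X_k$ on them with $dL_{pq}(X_k)\leq1/k$ on short pairs. After subtracting a Killing field, we may assume that $\max|X_k|=1$ and that $\max|X_k-Y|\geq1$ for every Killing field $Y$.

Extend $X_k$ measurably to $M$ by parallel transport from a nearest point of $\mathcal P_k$. Then
\begin{equation}\label{mono}
dL_{xy}(X_k)\leq o(1)\quad\text{locally uniformly on }\{0<d(x,y)<h\}.
\end{equation}
A subsequence converges weakly$^*$ in $L^\infty$ to a field $X$. For almost every short pair,
\[
\ip{X(x)}{\log_xy}+\ip{X(y)}{\log_yx}=-d(x,y)\,dL_{xy}(X)\geq0.
\]
Write $y=\exp_xv$. The Liouville measure $dx\,dv$ on $\{|v|<h\}$ is symmetric in $x$ and $y$. Each term on the left therefore has integral zero, being odd in $\log_xy$ or in $\log_yx$. So equality holds almost everywhere.

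Multiply this identity by $\varphi(|v|^2)v$, where $\varphi$ is a bump function, and integrate in $v$. This expresses $X(x)$ as the integral of $X$ against a smooth kernel, so $X$ is smooth. Letting $y\to x$ gives $\ip{\nabla_vX}{v}=0$. Thus $X$ is a Killing field.

Choose $p_k\in\mathcal P_k$ with $|X_k(p_k)-X(p_k)|\geq1$. We may assume that $p_k\to x$ and $X_k(p_k)\to\xi$. Apply (\ref{mono}) to the pairs $(p_k,y)$, and pass to the weak limit in $y$. For almost every $y$ near $x$ we get
\[
0\leq\ip{\xi}{\log_xy}+\ip{X(y)}{\log_yx}=\ip{\xi-X(x)}{\log_xy}.
\]
Hence $\xi=X(x)$, which contradicts the choice of $p_k$.

For the second item put $\|b\|=\sum|b_p|$. Suppose that $b$ is not in the compact convex set
\[
\Big\{\sum c_{pq}\nabla L_{pq}:\ c_{pq}\geq0,\ \sum c_{pq}\leq C\|b\|\Big\}.
\]
By separation there is $X$ with $\ip{b}{X}>C\|b\|\max(dL_{pq}(X))_+$. But with $Y$ as in the first item,
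\[
\ip{b}{X}=\ip{b}{X-Y}\leq C\|b\|\max\big(dL_{pq}(X)\big)_+,
\]
a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{BMMS} G. Bouchitt\'e, O. Mattei, G. W. Milton and P. Seppecher, On the forces that cable webs under tension can support and how to design cable webs to channel stresses, arXiv:1810.12421.

\bibitem{BK} C. Breiner and N. Kapouleas, Complete constant mean curvature hypersurfaces in Euclidean space of dimension four or higher, arXiv:1707.04008.

\bibitem{Bu} A. Butscher, CMC surfaces in Riemannian manifolds condensing to a compact network of curves, arXiv:0910.4442.

\bibitem{BM} A. Butscher and R. Mazzeo, CMC hypersurfaces condensing to geodesic segments and rays in Riemannian manifolds, arXiv:0812.3133.

\bibitem{Chew} L. P. Chew, Guaranteed-quality triangular meshes, Technical Report TR 89-983, Cornell University, 1989.

\bibitem{CW} R. Connelly and W. Whiteley, Second-order rigidity and prestress stability for tensegrity frameworks, \emph{SIAM J. Discrete Math.} 9 (1996), 453--491.

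\bibitem{Ka} N. Kapouleas, Complete constant mean curvature surfaces in Euclidean three-space, \emph{Ann. of Math.} 131 (1990), 239--330.

\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, The structure of complete embedded surfaces with constant mean curvature, \emph{J. Differential Geom.} 30 (1989), 465--503.

\bibitem{Ma} S. Ma, Constant mean curvature surfaces of Delaunay type along a closed geodesic, arXiv:1412.4240.

\bibitem{MMP} F. Mahmoudi, R. Mazzeo and F. Pacard, Constant mean curvature hypersurfaces condensing along a submanifold, arXiv:math/0405564.

\bibitem{MNS} F. C. Marques, A. Neves and A. Song, Equidistribution of minimal hypersurfaces for generic metrics, \emph{Invent. Math.} 216 (2019), 421--443.

\bibitem{MP2} R. Mazzeo and F. Pacard, Constant mean curvature surfaces with Delaunay ends, \emph{Comm. Anal. Geom.} 9 (2001), 169--237.

\bibitem{MP} R. Mazzeo and F. Pacard, Foliations by constant mean curvature tubes, arXiv:math/0308044.

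\bibitem{PX} F. Pacard and X. Xu, Constant mean curvature spheres in Riemannian manifolds, \emph{Manuscripta Math.} 128 (2009), 275--295.

\bibitem{RW} B. Roth and W. Whiteley, Tensegrity frameworks, \emph{Trans. Amer. Math. Soc.} 265 (1981), 419--446.

\bibitem{Ye} R. Ye, Foliation by constant mean curvature spheres, \emph{Pacific J. Math.} 147 (1991), 381--396.

\end{thebibliography}

\end{document}
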